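\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[definition]{Question}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\scl}{scl}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bV}{\mathbb V}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Infinite commutator width without quasimorphisms]{Infinite commutator width for finitely presented groups without quasimorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

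\begin{abstract}
We construct a finitely presented perfect group of infinite commutator width in which every square is a product of at most $118$ commutators. Its stable commutator length vanishes and all its quasimorphisms are bounded, although it carries an unbounded conjugation-invariant norm. This answers two questions of Burago, Ivanov and Polterovich. Real quasimorphisms are excluded by a discrete version of an argument of Bj\"orklund and Hartnick for reductive Lie algebras. The lower bound on the width comes from a quasimorphism with values in a normed group of exponent two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and history}
Let $G$ be a group, and write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. The \textbf{commutator length} $\cl(g)$ of $g\in[G,G]$ is the least number of commutators with product $g$. Its supremum is the \textbf{commutator width} of $G$, and
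\[
\scl(g)=\lim_{m\to\infty}\cl(g^m)/m
\]
is the \textbf{stable commutator length}. On a perfect group, $\cl$ is a conjugation-invariant norm. A group which carries an unbounded conjugation-invariant norm is called \textbf{unbounded}.

The usual way to prove that the commutator width is infinite is to find a suitable \textbf{quasimorphism}, that is, a function $q:G\to\R$ for which $|q(gh)-q(g)-q(h)|$ is bounded. By Bavard duality \cite{Bav}, this method succeeds exactly when $\scl$ is not identically zero. For instance, Caprace and Fujiwara \cite{CF} used it to obtain finitely presented simple groups of infinite commutator width. In 2007 Burago, Ivanov and Polterovich asked whether the method can fail for a finitely presented group \cite[Section 1.2.4]{BIP}.

\begin{question}\label{Q}
\begin{enumerate}[(i)]
\item Is there a finitely presented group with finite abelianization on which $\cl$ is unbounded while $\scl$ vanishes?
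\item Is there an unbounded finitely presented group all of whose quasimorphisms are bounded?
\end{enumerate}
\end{question}

Examples are known if finite presentability is dropped. For $n\geq6$ the group $\mathrm{SL}_n(\mathbb C[x])$ has infinite commutator width by work of Dennis and Vaserstein \cite{DV}, and vanishing $\scl$ by a theorem of Mimura \cite{Mim}. Closest to our result is the work of Muranov \cite{Mur}, who constructed finitely generated simple groups with both properties by imposing infinitely many relations. Coulon, Fournier-Facio and Ho \cite[Theorem 7.16]{CFH} recently passed from commutators to general words, again by a limit construction. We are not aware of an earlier finitely presented example for either part of Question \ref{Q}. This article provides one.

\subsection{Commuting decompositions and homogeneous quasimorphisms}
Every quasimorphism lies at bounded distance from a \textbf{homogeneous} one, which satisfies $q(g^m)=mq(g)$ for $m\in\Z$. Homogeneous quasimorphisms are constant on conjugacy classes and additive on commuting pairs \cite[Section 2.2]{Cal}.

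Bj\"orklund and Hartnick \cite[Section 2]{BjH} classified the functions with these last two properties on reductive Lie algebras and Lie groups. We borrow two steps from their argument. First, the Jordan decomposition splits an element into commuting parts, which can then be treated separately. Second, the nilpotent part is conjugate to twice itself, so its value is zero.

We impose a version of both steps by finitely many relations. For all words $h$ in a finite set of generators, we will have
\begin{equation}\label{Idea}
h^t=\tau_1(h)\cdots\tau_L(h),\qquad
\tau_i(h)^{s_{i,4}}=\tau_i(h)\,\tau_i(h)^{s_{i,2}}\,\tau_i(h)^{s_{i,3}},
\end{equation}
where the $\tau_i$ are fixed substitutions and the factors on each right hand side commute. A homogeneous quasimorphism then satisfies
\[
q(h)=\sum_i q(\tau_i(h))\qquad\text{and}\qquad q(\tau_i(h))=3\,q(\tau_i(h)),
\]
so that $q(h)=0$.

With two factors instead of three, the second relation is the one underlying the mitotic groups of Baumslag, Dyer and Heller \cite{BDH}. It would make $\tau_i(h)$ a product of two commutators, and the width would be finite. The use of a letter $t$ which conjugates a group into a well-behaved subgroup of itself, in order to obtain a finite presentation, goes back to \cite{BDH} and to Olshanskii and Sapir \cite{OS}.

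\subsection{Parity quasimorphisms}
Since $3\equiv1 \pmod 2$, the argument above says nothing about invariants of exponent two.

\begin{definition}
Let $\bB$ be an abelian group of exponent two with a norm $\|\cdot\|$, i.e.\ a subadditive function which is positive away from $0$ and vanishes at $0$. A function $f:G\to\bB$ is a \textbf{parity quasimorphism} if $f(1)=0$, $f(g^{-1})=f(g)$ for all $g$, and the \textbf{defect}
\[
D(f):=\sup_{g,h\in G}\|f(g)+f(h)+f(gh)\|
\]
is finite.
\end{definition}

For such a function $\|f(g^2)\|\leq D(f)$, so $\|f\|\leq 2kD(f)$ on products of $k$ squares. As $[g,h]=g^{-2}(gh^{-1})^2h^2$, we obtain
\begin{equation}\label{Lower}
\|f(g)\|\leq 6\,D(f)\cl(g)\qquad(g\in[G,G]).
\end{equation}
Counting infinitely many patterns modulo an integer in order to bound widths from below is an idea of Rhemtulla \cite{Rh}. Our basic example will be a sum over the syllables of a free product, as in the work of Rolli \cite{Rol}.

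\subsection{Statements of main results}
\begin{theorem}\label{Main}
There exist a finitely presented perfect group $G$ and a finite subset $\Sigma\subset G$ with the following properties.
\begin{enumerate}[(i)]
\item Every square in $G$ is a product of at most $118$ conjugates of elements $[g,\sigma]^{\pm1}$ with $g\in G$ and $\sigma\in\Sigma$.
\item $G$ admits an unbounded parity quasimorphism.
\end{enumerate}
\end{theorem}

Both parts of Question \ref{Q} therefore have a positive answer:

\begin{corollary}
The group $G$ has infinite commutator width, and there is no bound on the number of squares needed to express its elements. On the other hand, $\scl$ vanishes on $G$, every quasimorphism $G\to\R$ is bounded, and every cyclic subgroup of $G$ is bounded in every conjugation-invariant norm.
\end{corollary}
\begin{proof}
The first sentence follows from (ii) and the estimates leading to \eqref{Lower}. A conjugation-invariant norm satisfies $\|[g,\sigma]\|\leq2\|\sigma\|$, so by (i) it is bounded on the set of squares. Hence it is bounded on each cyclic subgroup, and in particular $\scl=0$. A homogeneous quasimorphism is bounded on commutators, hence on the elements $g^{2m}$, and thus it vanishes.
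\end{proof}

The difficulty lies in (ii). The relations \eqref{Idea} place copies of the group inside itself at every depth. A parity quasimorphism thus has to be extended infinitely many times, and its defect must not grow at any step. This is why $h$ is split into $L$ parts. Each part receives the weight $1/L$, and the tripling relation increases the defect in only one part at a time.

Unlike Muranov's groups, our example is not simple. It also contains non-abelian free subgroups. We leave open the following problem.

\begin{question}
Can a finitely presented group of infinite commutator width and vanishing $\scl$ be simple? Can it be amenable?
\end{question}

\subsection{Organization of the paper}
In Section \ref{sec:tripling} we embed an arbitrary finitely generated group $H$ into a group $K$ in which the tripling relations hold. In Section \ref{sec:generators} we embed $K$ into a group $\widehat H$ which has the same generating set as $H$. In both steps parity quasimorphisms extend without loss. In Section \ref{sec:fixed} we find a group with $\widehat H=H$ and equip it with an invariant parity quasimorphism. Theorem \ref{Main} is deduced in Section \ref{sec:fp}. The appendix constructs a labelled graph needed in Section \ref{sec:generators}.

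\section{Tripling relations}\label{sec:tripling}

From now on $L:=36$. Let $F$ be the free group on a finite set $C$, and let $H=F/N$ be a quotient of $F$. We call a parity quasimorphism $f$ on $H$ \textbf{normalized} if $D(f)\leq1$ and $f(c)=0$ for all $c\in C$.

\subsection{A graph of groups}
Consider the vertex groups
\[
P=H^L,\qquad W_1=\dots=W_L=H^3,\qquad Z=\langle z\rangle\cong\Z .
\]
Let $T_i:H\to P$ be the inclusion of the $i$-th factor. Let $\alpha_1,\alpha_2,\alpha_3:H\to H^3$ be the inclusions of the three factors, and let $\alpha_4$ be the diagonal embedding. We join $P$ to each $W_i$ by four edges $e_{i,1},\dots,e_{i,4}$ with edge group $H$ and relations
\[
T_i(h)\,e_{i,a}=e_{i,a}\,\alpha_a(h),
\]
and we join $P$ to $Z$ by one edge $e_0$ with trivial edge group. Let $K$ be the fundamental group of this graph of groups, based at $P$.

Put $c^{(i)}:=T_i(c)$ and $s_{i,a}:=e_{i,a}\bar e_{i,1}$, so that $s_{i,1}=1$, and identify $z$ with $e_0z\bar e_0$. Then $K$ is generated by the set of symbols
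\[
X:=\{c^{(i)}\mid c\in C,\ 1\leq i\leq L\}\cup\{s_{i,a}\mid 1\leq i\leq L,\ 2\leq a\leq 4\}\cup\{z\}.
\]
Defining relations are the copies $r^{(i)}$ of the elements $r\in N$, together with the following finite list, in which $c,d$ range over $C$:
\begin{equation}\label{Relations}
\begin{aligned}
[c^{(i)},d^{(j)}]&=1 &&(i\neq j),\\
[(c^{(i)})^{s_{i,a}},(d^{(i)})^{s_{i,b}}]&=1 &&(1\leq a<b\leq3),\\
(c^{(i)})^{s_{i,4}}&=c^{(i)}\,(c^{(i)})^{s_{i,2}}\,(c^{(i)})^{s_{i,3}}.
\end{aligned}
\end{equation}

We use the normal form theorem for graphs of groups \cite[Chapter I, \S5]{Ser}. Every element of the fundamental groupoid is represented by a reduced path $g_0y_1g_1\cdots y_kg_k$, where the $y_j$ are oriented edges and the \textbf{syllables} $g_j$ lie in vertex groups. A path is reduced if and only if it traces a geodesic in the Bass--Serre tree. Two reduced paths represent the same element if and only if they differ by \textbf{sliding} elements of edge groups across the edges $y_j$.

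\subsection{Strand diagrams}
Fix $1\leq i\leq L$. The \textbf{$i$-diagram} of a path $g_0y_1g_1\cdots y_kg_k$ is the following compact $1$-manifold. For each syllable in $P$ we draw one oriented interval, called a \textbf{strand}, and label it by the $i$-th coordinate of the syllable. For each syllable in $W_i$ we draw three strands, labelled by its three coordinates. The other syllables carry no strands.The strands of $g_j$ start at $y_j$ and end at $y_{j+1}$; those of $g_0$ start at the beginning of the path, and those of $g_k$ end at its end. Whenever $y_j$ is $e_{i,a}$ or its reverse, we join strand ends at $y_j$ by the following rule:
\begin{itemize}
\item If $a\leq3$, the $P$-strand is joined to the $a$-th $W_i$-strand.
\item If $a=4$, the $P$-strand is joined to the first $W_i$-strand, and the second $W_i$-strand is joined to the third.
\end{itemize}
All other ends stay free.

The \textbf{label} of a component is the product of the labels of its strands, read along the component, where a strand traversed backwards contributes the inverse of its label. The label of an arc is defined up to inversion, and that of a circle up to inversion and conjugation.

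\begin{lemma}\label{Sliding}
Sliding does not change the labels of the components.
\end{lemma}
\begin{proof}
Up to reversing the path, a slide replaces $p\,e_{j,a}\,w$ by $(pT_j(h))\,e_{j,a}\,(\alpha_a(h)^{-1}w)$. For $j\neq i$ this changes no strand of the $i$-diagram. Let $j=i$, let $x$ be the label of the $P$-strand, and write $w=(w_1,w_2,w_3)$. If $a\leq3$, only the two joined strands change, and the product $xw_a$ is preserved. If $a=4$, the two junctions contribute $xw_1$ and $w_2^{-1}w_3$, and both products are preserved.
\end{proof}

Choose once and for all a representative $h^\flat$ for the class of each $h\in H$ under conjugation and inversion. Let $f:H\to\bB$ be a function with $f(1)=0$ and $f(h^{-1})=f(h)$. For $k\in K$ we take the $i$-diagram of a reduced path representing $k$ and set
\[
\Lambda_if(k):=\sum_{\text{arcs}}f(\text{label})+\sum_{\text{circles}}f(\text{label}^\flat).
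\]
This is well defined by Lemma \ref{Sliding}, and $\Lambda_if(k^{-1})=\Lambda_if(k)$.

Let $\bA$ be the $\mathbb F_2$-vector space with basis $a_2,a_3,\dots$, normed by the number of non-zero coordinates, and put $a_0=a_1=0$. We define $\varepsilon:K\to\bA$ by
\[
\varepsilon(k):=\sum a_{|m|},
\]
where the sum runs over the syllables $z^m\in Z$ of a reduced path representing $k$. Finally we put
\[
f_K:=(\varepsilon,\Lambda_1f,\dots,\Lambda_Lf):K\to\bA\oplus\bB^L,
\]
and we equip the target with the norm
\[
\|(a,b_1,\dots,b_L)\|:=\frac1L\Big(\|a\|+\sum_{i=1}^L\|b_i\|\Big).
\]

\subsection{The defect estimate}
\begin{proposition}\label{PropK}
Let $f$ be a normalized parity quasimorphism on $H$. Then $f_K$ is a parity quasimorphism, and the following hold:
\begin{enumerate}[(i)]
\item $D(f_K)\leq1$.
\item $f_K(x)=0$ and $\|f_K(kx)+f_K(k)\|\leq1/3$ for all $x\in X^{\pm1}$ and $k\in K$.
\item $f_K(T_1(h)\cdots T_L(h))=(0,f(h),\dots,f(h))$ for all $h\in H$.
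\end{enumerate}
\end{proposition}
\begin{proof}
Part (iii) is clear, since the reduced path consists of one syllable. For $x\in X^{\pm1}$ every component of every diagram has its label in $C^{\pm1}\cup\{1\}$, and circles have label $1$. Moreover $\varepsilon(x)=0$, so $f_K(x)=0$.

Given $k_1,k_2,k_3\in K$, we estimate
\[
\delta:=f_K(k_1^{-1}k_2)+f_K(k_2^{-1}k_3)+f_K(k_1^{-1}k_3).
\]
Let $o$ be the base vertex of the Bass--Serre tree, and let $m$ be the median of the three vertices $k_jo$. Write $m=\beta V$, where $V$ is a vertex group and $\beta$ is an element of the fundamental groupoid leading from $P$ to $V$. Let $A_j$ be a reduced path representing $\beta^{-1}k_j$. Its first syllable lies in $V$.

The three geodesics from $m$ to the vertices $k_jo$ pairwise meet only in $m$. Hence, for $j\neq l$, the path $A_j^{-1}A_l$ is reduced once its two middle syllables are multiplied, and it represents $k_j^{-1}k_l$. Its $i$-diagram arises from those of $A_j$ and $A_l$ by gluing the initial ends of the strands of the first syllables. We call a component of the diagram of $A_j$ \textbf{central} if it contains such an initial end. A non-central component contributes to exactly two of the three terms of $\delta$, and so cancels. The same holds for every $Z$-syllable of $A_j$ other than a first syllable. There are three cases.

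\smallskip
\textsc{Case 1:} $V=P$. The $\bA$-coordinate of $\delta$ is zero. For each $i$, the $i$-diagram of $A_j$ has exactly one central component, which is an arc. Let $u_j$ be its label, read from the initial end. The $i$-th coordinate of $\delta$ equals
\begin{equation}\label{Triangle}
f(u_1^{-1}u_2)+f(u_2^{-1}u_3)+f(u_1^{-1}u_3),
\end{equation}
which has norm at most $1$. Thus $\|\delta\|\leq L\cdot\frac1L=1$.

\smallskip
\textsc{Case 2:} $V=W_i$. Only the $i$-th coordinate of $\delta$ can be non-zero. Let $b_j$ be the sum of $f$ over the labels of the central components of $A_j$, all of which are arcs. We compare $b_j+b_l$ with the contribution to $\Lambda_if(k_j^{-1}k_l)$ of the components obtained by gluing these arcs.

There are three gluing points. Concatenating two arcs changes the sum by an element of norm at most $1$. Closing an arc with label $h$ to a circle changes it by $f(h)+f(h^\flat)$, which has norm at most $2$. A circle uses two gluing points, so at most one circle is formed. The total error is therefore at most $4$. The terms $b_j$ cancel in $\delta$, whence $\|\delta\|\leq12/L=1/3$.

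\smallskip
\textsc{Case 3:} $V=Z$. Only the $\bA$-coordinate of $\delta$ can be non-zero, and it is a sum of three elements $a_m$. Thus $\|\delta\|\leq3/L$.

\smallskip
This proves (i). For (ii) take $(k_1,k_2,k_3)=(1,k,kx)$, so that $\delta=f_K(k)+f_K(kx)$. In Cases 2 and 3 we are done. In Case 1 the median is $ko$ or $kxo$, because the geodesic between these vertices has no interior vertex of type $P$. Choose $\beta=k$ or $\beta=kx$ accordingly. Then one of $A_2,A_3$ is the trivial path and the other represents $x^{\pm1}$. Hence $u_2=u_3=1$ for all but at most one index $i$, and for these indices \eqref{Triangle} vanishes. It follows that $\|\delta\|\leq1/L$.
\end{proof}

\section{Reducing the number of generators}\label{sec:generators}

The set $X$ has $L|C|+3L+1$ elements, so $K$ has many more generators than $H$. We remedy this by a form of graphical small cancellation \cite{Gro}. Parity quasimorphisms will be extended by summing over cosets of $K$, as in the work of Hull and Osin \cite{HO}. Their general extension theorem allows the defect to grow, which we cannot afford. We avoid the loss by working in a $\mathrm{CAT}(0)$ complex.

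\subsection{A non-positively curved complex of groups}
Suppose that the edges of a graph are oriented and labelled by elements of $C$. The \textbf{signed label} of a half-edge is $c$ if it is the initial half of an edge labelled $c$, and $c^{-1}$ if it is the terminal half. The following lemma is proved in the appendix.

\begin{lemma}\label{Graph}
There exist a finite set $C$ and a finite connected graph $\Theta$, with oriented edges labelled by $C$ and with some edges \textbf{marked}, such that the following hold:
\begin{enumerate}[(i)]
\item $\Theta$ has girth at least $6$.
\item Distinct half-edges at a vertex have distinct signed labels, and two distinct vertices have at most one signed label in common.
\item The unmarked edges form a spanning tree, and there are at least $L|C|+3L+1$ marked edges.
\item A reduced path with at most $7$ edges crosses marked edges at most once.
\end{enumerate}
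\end{lemma}

We fix such $C$ and $\Theta$, a base vertex $\theta_0$, and an injection of $X$ into the set of marked edges. For an edge $e$ we put $\eta_e:=x$ if $e$ corresponds to $x\in X$, and $\eta_e:=1$ otherwise. The marked edges give a free basis $(\gamma_e)$ of $\pi_1(\Theta,\theta_0)$. Define $\eta:\pi_1(\Theta,\theta_0)\to K$ by $\eta(\gamma_e)=\eta_e$, and let $\lambda:\pi_1(\Theta,\theta_0)\to F$ be the homomorphism which reads labels. We set
\[
\widehat H:=(F*K)\big/\ncl{\lambda(\gamma_e)^{-1}\eta(\gamma_e)\mid e\text{ marked}}.
\]

If $e$ corresponds to $x\in X$, then $x$ is equal in $\widehat H$ to the word $w_x:=\lambda(\gamma_e)\in F$. Let $\tau_i$ be the endomorphism of $F$ given by $\tau_i(c):=w_{c^{(i)}}$. Let $R\subset F$ be the finite set which consists of
\begin{itemize}
\item the relators \eqref{Relations}, with each $x\in X$ replaced by $w_x$, and
\item the words $\lambda(\gamma_e)$ for the marked edges $e$ which correspond to no element of $X$.
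\end{itemize}
Eliminating the generators in $X$ gives
\begin{equation}\label{Presentation}
\widehat H=F\big/\ncl{R\cup\tau_1(N)\cup\dots\cup\tau_L(N)}.
\end{equation}
Neither $R$ nor the $\tau_i$ depend on $N$.

Let $\Gamma$ be the covering graph of $\Theta$ with vertices $(k,\theta)$, $k\in K$, which has an edge from $(k,\theta)$ to $(k\eta_e,\theta')$ for every edge $e$ from $\theta$ to $\theta'$. The group $K$ acts freely on $\Gamma$ from the left. We give each edge of $\Gamma$ the length $\pi/3$.

\begin{lemma}\label{Complex}
The map $K\to\widehat H$ is injective. Moreover, $\widehat H$ acts on a $\mathrm{CAT}(0)$ complex $Y$ of equilateral triangles with two orbits of vertices, represented by $o$ and $v_0$, such that the following hold:
\begin{enumerate}[(i)]
\item The vertex $o$ has trivial stabilizer, and it is joined by an edge to $co$ for each $c\in C$.
\item The vertex $v_0$ has stabilizer $K$ and link $\Gamma$, and the edge from $v_0$ in direction $(k,\theta_0)$ ends at $ko$.
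\end{enumerate}
\end{lemma}
\begin{proof}
Attach the cone over $\Theta$ to the rose with petals $C$ by means of the labelling, and make all triangles equilateral. The cone over $\Theta$ is the quotient of the cone over $\Gamma$ by $K$, and this action is free away from the cone point. We thus obtain a complex of groups whose only non-trivial local group is $K$, at the cone point. By van Kampen's theorem its fundamental group is $\widehat H$.

A complex of groups over a finite piecewise Euclidean complex is developable, with $\mathrm{CAT}(0)$ simply connected development, provided its local developments are non-positively curved \cite[III.$\mathcal C$, Theorem 4.17]{BH}. In dimension two this means that no vertex link in a local development contains an injective loop shorter than $2\pi$ \cite[II.5.6]{BH}. Here all edges of links have length $\pi/3$, so we need girth at least $6$.

The link at the cone point is $\Gamma$, which covers $\Theta$, and Lemma \ref{Graph}(i) applies. The link at the vertex of the rose is the bipartite graph which joins each vertex of $\Theta$ to the signed labels of its half-edges. By Lemma \ref{Graph}(ii) it has no cycles of length $2$ or $4$. The development $Y$ has the stated properties by construction.
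\end{proof}

\subsection{Extension without loss}
We call the vertices in the orbit of $v_0$ \textbf{apices}. For an apex $v$ and points $y,y'\neq v$ of $Y$, let $d_v(y,y')$ be the distance in the link of $v$ between the directions of the geodesics $[v,y]$ and $[v,y']$. Since local geodesics in a $\mathrm{CAT}(0)$ space are geodesics, we have
\begin{equation}\label{Angle}
v\in[y,y']\iff d_v(y,y')\geq\pi .
\end{equation}

Define a $K$-equivariant map $\kappa:\Gamma\to K$ by $\kappa(k,\theta)=k$ on vertices, and by sending each interior point of an edge to the image of its initial vertex. For an apex $v=gv_0$ we set
\[
k_v(y,y'):=\kappa(\xi)^{-1}\kappa(\xi')\in K,
\]
where $\xi,\xi'\in\Gamma$ are the directions of $g^{-1}y$ and $g^{-1}y'$ at $v_0$. This does not depend on the choice of $g$, and
\[
k_v(y,y')\,k_v(y',y'')=k_v(y,y'').
\]
If $d_v(y,y')<2\pi$, then the vertices of $\Gamma$ used to compute $\kappa(\xi)$ and $\kappa(\xi')$ are joined by a reduced path with at most $7$ edges. Lemma \ref{Graph}(iv) therefore yields
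\begin{equation}\label{Small}
d_v(y,y')<2\pi\ \Longrightarrow\ k_v(y,y')\in X^{\pm1}\cup\{1\}.
\end{equation}

For a function $u$ on $K$ with values in an abelian group we define a function $Eu$ on $\widehat H$ by the finite sum
\[
Eu(g):=\sum_{v\in[o,go]\text{ apex}}u(k_v(o,go)).
\]

\begin{proposition}\label{PropE}
Let $u$ be a parity quasimorphism on $K$ with $D(u)\leq1$. Assume that $u(x)=0$ and $\|u(kx)+u(k)\|\leq1/3$ for all $x\in X^{\pm1}$ and $k\in K$. Then $Eu$ is a normalized parity quasimorphism on $\widehat H$, and $Eu|_K=u$.
\end{proposition}
\begin{proof}
Put $u_v(y,y'):=u(k_v(y,y'))$, which is symmetric in $y$ and $y'$. By \eqref{Small} it vanishes unless $d_v(y,y')\geq2\pi$. In view of \eqref{Angle} we may thus sum over all apices:
\[
Eu(g^{-1}g')=\sum_v u_v(go,g'o).
\]
In particular $Eu(1)=0$ and $Eu(g^{-1})=Eu(g)$. The edge from $o$ to $co$ is a geodesic and contains no apex, so $Eu(c)=0$.

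Let $k\in K$. An apex $v\neq v_0$ lies on neither of the edges $[o,v_0]$ and $[v_0,ko]$, so that
\[
d_v(o,ko)\leq d_v(o,v_0)+d_v(v_0,ko)<2\pi .
\]
Hence $Eu(k)=u_{v_0}(o,ko)=u(k)$.

It remains to bound the defect. Given $y_1,y_2,y_3$ in the orbit of $o$, we must show that the sum of the elements
\[
\delta_v:=u_v(y_1,y_2)+u_v(y_2,y_3)+u_v(y_1,y_3)
\]
has norm at most $1$. Each $\delta_v$ has norm at most $D(u)\leq1$, and it vanishes in the following two situations:
\begin{enumerate}[(a)]
\item The apex $v$ lies on at most one side of the geodesic triangle $y_1y_2y_3$. Then two of the three distances $d_v(y_j,y_l)$ are less than $\pi$, so all three are less than $2\pi$.
\item Two of the points $y_j$ have the same direction at $v$. Then one term of $\delta_v$ is $u(1)$ and the other two agree.
\end{enumerate}
Two sides with a common endpoint $y_j$ intersect in a segment starting at $y_j$. Let $p_j$ be the other endpoint of this segment. By (a) and (b), $\delta_v$ can be non-zero only if $v\in\{p_1,p_2,p_3\}$.

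\smallskip
\textsc{Case 1:} Some point lies on all three sides. Then the triangle is a tripod, so $p_1=p_2=p_3$. At most one $\delta_v$ is non-zero, and we are done.

\smallskip
\textsc{Case 2:} No point lies on all three sides. Suppose that $v=p_1$ is an apex. Then $v\notin[y_2,y_3]$, so $x:=k_v(y_2,y_3)$ lies in $X^{\pm1}\cup\{1\}$ by \eqref{Angle} and \eqref{Small}. With $k:=k_v(y_1,y_2)$ we get $\delta_v=u(k)+u(kx)$, which has norm at most $1/3$. The same applies to $p_2$ and $p_3$, and the total is at most $1$.
\end{proof}

\section{A self-similar group}\label{sec:fixed}

\subsection{The fixed point}
We now specialize to the normal subgroup
\[
N:=\ncl{\tau_{i_1}\cdots\tau_{i_k}(r)\mid r\in R,\ k\geq0,\ 1\leq i_1,\dots,i_k\leq L}
\]
of $F$. It is the normal closure of $R\cup\tau_1(N)\cup\dots\cup\tau_L(N)$. By \eqref{Presentation}, the group $H=F/N$ therefore satisfies $\widehat H=H$ as a quotient of $F$. Lemma \ref{Complex} gives inclusions
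\[
H^L=P\subset K\subset H,
\]
under which $T_i$ is the map induced by $\tau_i$. In particular,
\[
\varphi(h):=T_1(h)\cdots T_L(h)
\]
defines an injective endomorphism of $H$.

\subsection{An invariant parity quasimorphism}
\begin{theorem}\label{Invariant}
There is a parity quasimorphism $f$ on $H$ which satisfies $f\circ\varphi=f$ and is unbounded on $[H,H]$.
\end{theorem}
\begin{proof}
For each finite word $w$ in the alphabet $\{1,\dots,L\}$ we define a function $f_w:H\to\bA$ by the recursion
\[
f_\emptyset:=E\varepsilon,\qquad f_{iw}:=E\Lambda_if_w .
\]
Let $f^{(k)}:=(f_w)_{|w|<k}$. This function takes values in a finite power of $\bA$, which we norm by giving the coordinate $w$ the weight $L^{-|w|-1}$.

The operators $\Lambda_i$ and $E$ act coordinatewise, so that
\[
f^{(k+1)}=E\big((f^{(k)})_K\big),
\]
and the weights agree with the norm chosen in Section \ref{sec:tripling}. Starting from $f^{(0)}=0$, Propositions \ref{PropK} and \ref{PropE} show by induction that every $f^{(k)}$ is a normalized parity quasimorphism. They also give
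\begin{equation}\label{Restrict}
f_\emptyset|_K=\varepsilon,\qquad f_{iw}|_K=\Lambda_if_w,\qquad f_\emptyset\circ\varphi=0,\qquad f_{iw}\circ\varphi=f_w .
\end{equation}
Since $f^{(k)}$ is normalized, $\|f^{(k)}(h)\|$ is at most the word length $|h|$. Letting $k\to\infty$ we obtain
\begin{align}
\sum_wL^{-|w|}\|f_w(h)\|&\leq L|h|,\label{Summable}\\
\sum_wL^{-|w|}\|f_w(g)+f_w(h)+f_w(gh)\|&\leq L.\label{Defect}
\end{align}

Let $\Omega$ be the space of left-infinite words in $\{1,\dots,L\}$ with the uniform product measure, and let $\Omega_w$ be the set of words which end in $w$. Then $\Omega_w$ has measure $L^{-|w|}$ and is the disjoint union of the sets $\Omega_{iw}$. Let $\bV$ be the group of measurable functions $b:\Omega\to\bA$ with $\|b\|:=\int_\Omega\|b(\omega)\|\,d\omega<\infty$, modulo null sets. It has exponent two. We define $f:H\to\bV$ by
\[
f(h):=\sum_w\mathbf 1_{\Omega_w}\,f_w(h).
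\]
By \eqref{Summable}, almost every point of $\Omega$ sees only finitely many non-zero terms, and $f(h)\in\bV$. By \eqref{Defect}, $f$ is a parity quasimorphism with $D(f)\leq L$. By \eqref{Restrict},
\[
f(\varphi(h))=\sum_w\sum_{i=1}^L\mathbf 1_{\Omega_{iw}}\,f_w(h)=f(h).
\]

Finally, let $s:=s_{1,2}$ and $m\geq2$, put $M:=2+3+\dots+(m+1)$, and consider
\[
h_m:=z^2s\,z^3s\cdots z^{m+1}s\,z^{-M}s^{-m}\in[K,K].
\]
Substituting $z^j=e_0z^j\bar e_0$ and $s=e_{1,2}\bar e_{1,1}$ gives a reduced path all of whose syllables outside $Z$ are trivial. By \eqref{Restrict} we have $f_w(h_m)=0$ for $w\neq\emptyset$, while
\[
f_\emptyset(h_m)=a_2+\dots+a_{m+1}+a_M .
\]
Hence $\|f(h_m)\|=m+1$.
\end{proof}

\section{The finitely presented examples}\label{sec:fp}

\subsection{A first example}
Consider the finitely presented group
\[
G_0:=\big\langle\,C,\,t\ \big|\ R,\quad c^t=\tau_1(c)\cdots\tau_L(c)\ \ (c\in C)\,\big\rangle .
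\]
We write $s_{i,a}$ also for the element $w_{s_{i,a}}$ of $G_0$, and denote the finite set of these elements by $S$.

\begin{proposition}\label{G0}
\begin{enumerate}[(i)]
\item The square of every element of $[G_0,G_0]$ is a product of at most $108$ conjugates of elements $[y,s]^{\pm1}$ with $y\in G_0$ and $s\in S$.
\item $G_0$ admits a parity quasimorphism which is unbounded on $[G_0,G_0]$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The set $R$ contains the relators \eqref{Relations}. Thus the factors on each right hand side of \eqref{Idea} commute in $G_0$, and both sides of each equation are homomorphisms $F\to G_0$ as functions of $h$. They agree on $C$, so \eqref{Idea} holds for all $h\in F$.

Let $H_0$ be the subgroup generated by $C$. Since $H_0^t\subset H_0$, the ascending union $\bigcup_{k\geq0}t^kH_0t^{-k}$ is a normal subgroup with cyclic quotient, and so it contains $[G_0,G_0]$. Every $\nu\in[G_0,G_0]$ is therefore conjugate to a commuting product $\tau_1(h)\cdots\tau_L(h)$. Consequently $\nu^2$ is conjugate to $\tau_1(h)^2\cdots\tau_L(h)^2$.

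For $y=\tau_i(h)$, the second equation of \eqref{Idea} reads
\[
[y,s_{i,4}]=y\,[y,s_{i,2}]\,y\,[y,s_{i,3}]=y^2\,[y,s_{i,2}]^y\,[y,s_{i,3}].
\]
Hence $y^2$ is a product of three elements of the required form, and $3L=108$.

(ii) The group $G_0$ maps onto the ascending HNN extension
\[
\overline G:=\langle H,t\mid h^t=\varphi(h)\ (h\in H)\rangle=\overline H\rtimes\langle t\rangle,
\qquad \overline H:=\bigcup_{k\geq0}t^kHt^{-k}.
\]
Let $f$ be as in Theorem \ref{Invariant}. Since $f\circ\varphi=f$, the formula $f(t^kht^{-k}):=f(h)$ extends $f$ to $\overline H$. The extension has the same defect and is invariant under conjugation by $t$. It follows that $f(\nu t^j):=f(\nu)$, for $\nu\in\overline H$ and $j\in\Z$, defines a parity quasimorphism on $\overline G$. Its pullback to $G_0$ is unbounded on $[G_0,G_0]$, because this subgroup maps onto $[\overline G,\overline G]\supset[H,H]$.
\end{proof}

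\subsection{A perfect example}
The group $G_0$ maps onto $\Z$. We remove its abelianization by passing to a subgroup of a wreath product.

\begin{proof}[Proof of Theorem \ref{Main}]
Let
\[
B:=\{(g_1,\dots,g_5)\in G_0^5\mid g_1\cdots g_5\in[G_0,G_0]\},\qquad G:=B\rtimes A_5,
\]
where the alternating group permutes the coordinates. By a theorem of Bridson, Howie, Miller and Short \cite[Theorem A]{BHMS}, a subgroup of a direct product of finitely many finitely presented groups is finitely presented if its projection to each pair of factors has finite index. The group $B$ projects onto each pair of factors. Hence $B$ and $G$ are finitely presented.

Put
\[
\Sigma:=A_5\cup\{(s,1,s^{-1},1,1)\mid s\in S\},
\]
and call the conjugates in $G$ of the elements $[g,\sigma]^{\pm1}$, with $g\in G$ and $\sigma\in\Sigma$, \textbf{special}. For $y\in G_0$ write $\iota(y):=(y,1,1,1,1)$. For $y,y'\in G_0$ we have
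\begin{equation}\label{Embed}
\iota([y,y'])=\big[(y,y^{-1},1,1,1),\,(y',1,y'^{-1},1,1)\big].
\end{equation}
Moreover, conjugation by $(y,y^{-1},1,1,1)\in B$ acts on $\iota([G_0,G_0])$ as conjugation by $y$. By Proposition \ref{G0}(i), the element $\iota(\nu)^2$ is thus a product of at most $108$ special elements for every $\nu\in[G_0,G_0]$.

For $2\leq j\leq5$, let $d_j(y)\in B$ have the entry $y$ in position $j$, the entry $y^{-1}$ in position $1$, and trivial entries elsewhere. Write $\{1,\dots,5\}=\{1,j,k,l,m\}$. Let $b\in B$ have $y$ in position $j$ and $y^{-1}$ in position $k$, and let $\rho:=(1\,j)(l\,m)$. Then $d_j(y)=b\rho b^{-1}\rho^{-1}$, so $d_j(y)$ is special. Every element of $A_5$ is a commutator in $A_5$, and hence special as well.

An arbitrary element $g=(g_1,\dots,g_5)\,\sigma$ of $G$ can be written as
\[
g=\iota(\nu)\,u,\qquad \nu:=g_1\cdots g_5\in[G_0,G_0],\qquad u:=d_5(g_5)\cdots d_2(g_2)\,\sigma .
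\]
Here $u$ is a product of five special elements. Together with \eqref{Embed} this shows that $G$ is perfect. Furthermore,
\[
g^2=\iota(\nu)^2\cdot u^{\iota(\nu)}\cdot u
\]
is a product of at most $108+10$ special elements, which proves (i).

For (ii), let $f$ be the parity quasimorphism of Proposition \ref{G0}(ii), and put
\[
f_G\big((g_1,\dots,g_5)\,\sigma\big):=f(g_1)+\dots+f(g_5).
\]
This sum is invariant under permutations of the coordinates, so $f_G$ is a parity quasimorphism with $D(f_G)\leq5D(f)$. It is unbounded, since $f_G(\iota(\nu))=f(\nu)$ for all $\nu\in[G_0,G_0]$.
\end{proof}

\appendix
\section{A labelled graph}

\begin{proof}[Proof of Lemma \ref{Graph}]
Let $p$ be a prime with $p^2\geq18Lp+3L$; for $L=36$ one may take $p=653$. Put $C:=\{1,\dots,18\}\times\mathbb F_p$.

Consider the square grid on $\mathbb F_p^2$. It has a horizontal edge from $(x,y)$ to $(x+1,y)$ and a vertical edge from $(x,y)$ to $(x,y+1)$ for each $(x,y)$. Let $\Theta$ be obtained by subdividing each of these edges into nine segments. We number the segments of a horizontal edge by $1,\dots,9$ and those of a vertical edge by $10,\dots,18$. If a grid edge starts at $(x,y)$, then its segment with number $j$ receives the label $(j,x+jy)$. Choose a spanning tree of the grid, and mark the middle segment of each grid edge outside this tree.

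Property (i) is clear. The unmarked edges form a spanning tree of $\Theta$, and the number of marked edges is
\[
2p^2-(p^2-1)=p^2+1\geq L|C|+3L+1,
\]
which is (iii). Between two crossings of marked edges a reduced path traverses at least eight other edges, which gives (iv).

For (ii), note that a vertex of $\Theta$ is determined by a type and a position $(x,y)\in\mathbb F_p^2$. Either it is the grid vertex $(x,y)$, or it is the common endpoint of the segments $j$ and $j+1$ on a grid edge starting at $(x,y)$. The half-edges at a vertex have distinct numbers, namely $1,9,10,18$ or $j,j+1$, and thus distinct signed labels. A signed label with number $j$ determines the type of the vertex at which it occurs, and also the value of $x+jy$ at that vertex. Since $p>18$, two signed labels with different numbers determine $(x,y)$. Hence two vertices which share two signed labels are equal.
\end{proof}

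\begin{thebibliography}{99}

\bibitem{BDH} G. Baumslag, E. Dyer, A. Heller, \textit{The topology of discrete groups}, J. Pure Appl. Algebra 16 (1980), 1--47.

\bibitem{Bav} C. Bavard, \textit{Longueur stable des commutateurs}, Enseign. Math. 37 (1991), 109--150.

\bibitem{BjH} M. Bj\"orklund, T. Hartnick, \textit{Quasi-state rigidity for finite-dimensional Lie algebras}, arXiv preprint, 2014.

\bibitem{BH} M. R. Bridson, A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BHMS} M. R. Bridson, J. Howie, C. F. Miller III, H. Short, \textit{On the finite presentation of subdirect products and the nature of residually free groups}, Amer. J. Math. 135 (2013), 891--933.

\bibitem{BIP} D. Burago, S. Ivanov, L. Polterovich, \textit{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008), 221--250; arXiv:0710.1412.

\bibitem{Cal} D. Calegari, \textit{scl}, MSJ Memoirs 20, Mathematical Society of Japan, 2009.

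\bibitem{CF} P.-E. Caprace, K. Fujiwara, \textit{Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups}, Geom. Funct. Anal. 19 (2010), 1296--1319.

\bibitem{CFH} R. Coulon, F. Fournier-Facio, M.-C. Ho, \textit{First-order theory of torsion-free Tarski monsters}, arXiv:2508.21244.

\bibitem{DV} R. K. Dennis, L. N. Vaserstein, \textit{On a question of M. Newman on the number of commutators}, J. Algebra 118 (1988), 150--161.

\bibitem{Gro} M. Gromov, \textit{Random walk in random groups}, Geom. Funct. Anal. 13 (2003), 73--146.

\bibitem{HO} M. Hull, D. Osin, \textit{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013), 2635--2665.

\bibitem{Mim} M. Mimura, \textit{On quasi-homomorphisms and commutators in the special linear group over a Euclidean ring}, arXiv:0911.1341.

\bibitem{Mur} A. Muranov, \textit{Finitely generated infinite simple groups of infinite square width and vanishing stable commutator length}, J. Topol. Anal. 2 (2010); arXiv:0909.2294.

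\bibitem{OS} A. Yu. Olshanskii, M. V. Sapir, \textit{Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. IH\'ES 96 (2002), 43--169.

\bibitem{Rh} A. H. Rhemtulla, \textit{A problem of bounded expressibility in free products}, Proc. Cambridge Philos. Soc. 64 (1968), 573--584.

\bibitem{Rol} P. Rolli, \textit{Quasi-morphisms on free groups}, arXiv:0911.4234.

\bibitem{Ser} J.-P. Serre, \textit{Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
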